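\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathds 1}
\newcommand{\uh}{u_{\mathrm{hom}}}
\newcommand{\Hm}{{\dot H^{-1}}}
\newcommand{\iso}{\mathrm{iso}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
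\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The Caflisch--Luke paradox: sharp bounds]{The Caflisch--Luke paradox: sharp bounds for the scalar model and for Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random cloud of rigid spheres that settle in a Stokes fluid. Caflisch and Luke predicted that in dimension $3$ the variance of their velocities grows linearly with the size of the system. Upper bounds of this order are known for uniformly separated spheres. We prove that the divergence does occur, both for Stokes flow and for Gloria's scalar model. For separated spheres, the infinite-volume problem is solvable exactly when the Coulomb energy is finite. Under a multiscale Poincar\'e inequality, its solution is a linear function of the density up to a stationary square-integrable field. This gives a necessary and sufficient condition for finite variance, and the exact rate and constant of the divergence in dimensions $3$ and $4$. For hard spheres at equilibrium, with no minimal gap, we prove the Caflisch--Luke lower bound at every activity, and the matching upper bound at small activity in a three-dimensional periodic tank.
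\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The paradox for Stokes flow and for its scalar version}

A sphere that falls in a viscous fluid creates a flow which decays like $|x|^{2-d}$. By adding up such flows over a random cloud, Caflisch and Luke \cite{CL} found that for $d=3$ the velocity variance is proportional to the size of the tank, although the mean settling speed stays bounded \cite{Bat}. The true flow is not such a sum, since it must be rigid on each particle. For the resulting many-body problem, upper bounds of the predicted order were obtained by Gloria \cite{G} for a scalar model and by Duerinckx and Gloria \cite{DGsed} for Stokes flow. The paradox itself is a lower bound, which to our knowledge has not been proved for either model.

\medskip

Let $d\ge2$ and $\rho\ge2$, and let $\cS_\rho$ be the set of configurations $\cP=\{x_i\}_i\subset\R^d$ with $|x_i-x_j|\ge\rho$ for $i\ne j$. The particles are the balls $B_i$ of radius $1$ centered at the $x_i$, and $\cB=\cup_iB_i$. They may touch if $\rho=2$. We treat two models at once.
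\begin{itemize}
\item \emph{Stokes model.} Fields $v$ take values in $\R^d$, gravity $e$ is a unit vector, $Dv=\frac1{\sqrt2}(\nabla v+\nabla v^T)$, and $P_k=\mathrm{Id}-|k|^{-2}k\otimes k$.
\item \emph{Scalar model.} Fields are real-valued, $e=1$, $Dv=\nabla v$, $P_k=1$, and $\Div v=0$ by convention.
\end{itemize}
A field $v\in H^1_{\rm loc}$ is \emph{solenoidal} if $\Div v=0$, and \emph{admissible} if in addition $Dv=0$ in $\cB$. Let $\cP$ be stationary and ergodic with volume fraction $\theta=\E[\one_\cB]>0$, and set $f=(\one_\cB-\theta)e$. We look for an admissible field $u$ such that
\begin{equation}\label{e.pde}
\int Du:Dv=\int f\cdot v\qquad\text{for all admissible $v$ with compact support.}
\end{equation}
In the Stokes model this is the weak form of the Stokes equations, with the balance of forces and torques on each particle. In the scalar model it reads
\[
-\triangle u=-\theta\ \text{ in }\R^d\setminus\cB,\qquad u|_{B_i}\equiv u_i,\qquad\int_{\partial B_i}\partial_nu=-(1-\theta)|B_i|,
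\]
which is the equation of \cite{G} up to a dilation and a constant factor. The three questions raised in \cite{G} are: (I) when is the problem well-posed, (II) when is the mean velocity finite, and (III) when is the variance finite?

\medskip

Notation:
\begin{itemize}
\item $B^r(x)$ is the ball of radius $r$ centered at $x$, $B^r=B^r(0)$, $B=B^1$, and $Q_L=(-\frac L2,\frac L2)^d$. We set $\mu_3(R)=R$ and $\mu_4(R)=\log R$.
\item $\|X\|_q=\E[|X|^q]^{1/q}$ is a norm in probability, while $\|\cdot\|_{L^p}$ and $\|g\|_\Hm=\|\nabla\triangle^{-1}g\|_{L^2}$ are norms in space. We set $[F](x)=(\fint_{B^1(x)}|F|^2)^{1/2}$ and $\|F\|_{2,q}^2=\int\|F(x)\|_q^2dx$.
\item The spectral measure $\nu_F$ of a stationary field $F$ is defined by $\E[F(x)\cdot F(0)]=\int e^{ik\cdot x}d\nu_F(k)$. By ergodicity, $\nu_F(\{0\})=0$ if $\E F=0$.
\item The constants $C$ and those in $\lesssim,\gtrsim,\simeq$ depend on $d$ and on the ensemble of particles, but not on the scale parameters $T,L,R,N,\ell$.
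\end{itemize}

\subsection{Massive approximation and main results}

Let $\cV$ be the space of stationary admissible fields with $\|v\|_2+\|\nabla v\|_2<\infty$, and set $m=\one_{\R^d\setminus\cB}$. The fluid fills at least a fixed fraction of every ball of radius $2$, so Poincar\'e's inequality gives
\begin{equation}\label{e.coer}
\E|v|^2\lesssim\E[m|v|^2+|\nabla v|^2]\qquad\text{for all stationary }v.
\end{equation}
Moreover $\|Dv\|_2=\|\nabla v\|_2$ for solenoidal fields with centered stationary gradient. Hence for $T\ge1$ there is a unique $u_T\in\cV$ such that
\begin{equation}\label{e.massive}
\E[\tfrac1Tm\,u_T\cdot v+Du_T:Dv]=\E[f\cdot v]\qquad\text{for all }v\in\cV.
\end{equation}
This is the massive approximation of \cite{G}. Its mean settling speed is $\bar u_T=\theta^{-1}\E[\one_\cB\,e\cdot u_T]$. By a \emph{solution} we mean an admissible random field $u$, defined up to a random additive constant, whose gradient is stationary, centered and square-integrable, and such that
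\begin{equation}\label{e.weak}
\E[Du:Dv]=\E[f\cdot v]\qquad\text{for all }v\in\cV.
\end{equation}
Such a field satisfies \eqref{e.pde} almost surely. Questions (I) and (II) are decided by the Coulomb energy
\[
W=\int_{\R^d}\frac{|P_ke|^2}{|k|^2}\,d\nu_f(k).
\]

\begin{theor}\label{th:exist}
Let $d\ge2$ and $\rho\ge2$, and let $\cP$ be stationary and ergodic with values in $\cS_\rho$.
\begin{enumerate}[(i)]
\item If $W<\infty$, there is a solution $u$ such that, as $T\uparrow\infty$,
\[
\E[\tfrac1T|u_T|^2+|\nabla u_T-\nabla u|^2]\to0,\qquad\bar u_T\uparrow\bar u:=\frac{\E|\nabla u|^2}{\theta(1-\theta)}\le\frac W{\theta(1-\theta)}.
\]
\item If $\rho>2$, there is at most one solution. If moreover $W=\infty$, there is none, and $\bar u_T\to\infty$.
\end{enumerate}
\end{theor}

For question (III) we use the mixing condition of \cite{G}, where the weight is exponential, in the more general form of \cite{DGhom}.

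\begin{defin}[\cite{DGfun}]
The process $\cP$ satisfies a \emph{multiscale Poincar\'e inequality} if there is a non-increasing weight $\varpi$, decaying faster than any power, such that for all random variables $Y=Y(\cP)$,
\begin{equation}\label{e.SG}
\Var Y\le\int_1^\infty\int_{\R^d}\E\big[(\osc_{B^\ell(y)}Y)^2\big]\,dy\,\varpi(\ell)\,d\ell.
\end{equation}
Here $\osc_UY$ is the essential oscillation of $Y(\cP')$ over the configurations $\cP'\in\cS_\rho$ that agree with $\cP$ outside $U$.
\end{defin}

Under \eqref{e.SG} we have $d\nu_f=(2\pi)^{-d}s(k)dk$ with $s$ bounded (Lemma~\ref{lem:lin}), so $W<\infty$ for $d\ge3$. The structure factor $s$ is the Fourier transform of $c(x)=\operatorname{Cov}[\one_\cB(x);\one_\cB(0)]$. The process is called hyperuniform if $s(0)=0$.

Let $\rho>2$, and let $A$ be a trace-free symmetric matrix (a vector in the scalar model). The corrector $\phi_A$ minimizes $\E|A+D\phi|^2$ among the solenoidal fields $\phi$ with centered stationary gradient such that $A+D\phi=0$ in $\cB$. The minimum $A:\bar aA$ defines the effective viscosity (or conductivity) $\bar a$, which satisfies $1\le\bar a\lesssim1$. Let $\bar G$ be the Green's function of the homogenized equation: $\bar Gg=\bar G*g$ is solenoidal, and $\int\bar aD\bar Gg:Dv=\int g\cdot v$ for solenoidal $v$. Its symbol $M(k)$ is homogeneous of degree $-2$, and $|M(k)e|\simeq|k|^{-2}|P_ke|$. For $d\ge3$ we define
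\[
\uh(x)=\int_{\R^d}\big(\bar G(x-y)-\bar G(-y)\big)f(y)\,dy,
\]
where the integral converges in $L^2(\Omega)$. This field is linear in $\one_\cB$.

\begin{theor}\label{th:sharp}
Let $d\ge3$ and $\rho>2$, and assume in addition that $\cP$ satisfies \eqref{e.SG}.
\begin{enumerate}[(i)]
\item Up to an additive constant, $u=\uh+\psi$, where $\psi$ is stationary and $\E|\psi|^2<\infty$.
\item The following are equivalent: $u$ can be chosen stationary with $\E|u|^2<\infty$; $\sup_T\E|u_T|^2<\infty$; and
\begin{equation}\label{e.crit}
\int_{\R^d}\frac{|P_ke|^2}{|k|^4}\,s(k)\,dk<\infty.
\end{equation}
If $\int(1+|x|^2)|c(x)|dx<\infty$, they hold if and only if $d\ge5$ or $s(0)=0$.
\item Let $d\in\{3,4\}$, $c\in L^1$ and $s(0)>0$. As $|x|\to\infty$, the mean square relative velocity $\sigma^2(x)=\E\big[|u(x)-u(0)|^2\,\big|\,0,x\in\cB\big]$ of two particles satisfies
\begin{equation}\label{e.asympt}
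\sigma^2(x)=(1+o(1))\,s(0)\times\begin{cases}\displaystyle\frac1{8\pi^2}\int_{\mathbb S^2}|\xi\cdot x|\,|M(\xi)e|^2d\xi&:\ d=3,\\[3mm]\displaystyle\frac{\log|x|}{8\pi^4}\int_{\mathbb S^3}|M(\xi)e|^2d\xi&:\ d=4.\end{cases}
\end{equation}
Moreover, for $T$ large,
\begin{equation}\label{e.ratesT}
\E|u_T|^2\simeq\mu_d(\sqrt T),\qquad\bar u-\bar u_T\simeq\tfrac1T\mu_d(\sqrt T).
\end{equation}
\end{enumerate}
\end{theor}

The two examples of \cite{G} are the hardcore Poisson process and the random parking measure. They satisfy \eqref{e.SG} by \cite{DGfun}, and they have exponentially decaying correlations and $s(0)>0$ by \cite{PY,SPY}. So (iii) applies to them for every $\rho>2$. They are isotropic, so $\bar a$ is a number, and for $d=3$ formula \eqref{e.asympt} becomes
\[
\sigma^2(x)\sim\frac{s(0)}{4\pi\bar a^2}|x|\quad\text{(scalar)},\qquad\sigma^2(x)\sim\frac{s(0)}{16\pi\bar a^2}\Big(3-\frac{(e\cdot x)^2}{|x|^2}\Big)|x|\quad\text{(Stokes)}.
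\]
In particular, the particle velocities cannot be stationary with finite variance.

\medskip

Our last result concerns hard spheres at equilibrium in a finite tank, with no minimal gap. The tank $Q_L$ is either periodic or has no-slip walls. Given an activity $z>0$, let $\cP$ be a Poisson process of intensity $z$, on the torus $Q_L$ or on $Q_{L-2}$ respectively, conditioned on $|x_i-x_j|\ge2$ for all $i\ne j$. Let $u$ solve \eqref{e.pde} with $\theta=L^{-d}\E|\cB|$. Here $u$ and the test fields are periodic with zero mean in the first case, and belong to $H^1_0(Q_L)$ in the second. Set
\[
u_i=\fint_{B_i}u,\qquad\bar V_L=\frac{\E\sum_iu_i}{\E\,\#\cP},\qquad\sigma_L^2=\frac{\E\sum_i|u_i-\bar V_L|^2}{\E\,\#\cP}.
\]

\begin{theor}\label{th:gibbs}
The following holds for $L$ large enough, with constants depending on $d$ and $z$.
\begin{enumerate}[(i)]
\item For $d\in\{3,4\}$, every $z>0$, and both tanks, $\sigma_L^2\gtrsim\mu_d(L)$.
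\item There is $z_0>0$ such that for $d=3$, $z\le z_0$, and the periodic tank,
\[
0\le e\cdot\bar V_L\lesssim1\qquad\text{and}\qquad\sigma_L^2\simeq L.
\]
\end{enumerate}
\end{theor}

Part (ii) is the Caflisch--Luke paradox for a dilute suspension, with all hydrodynamic interactions included. Part (i) uses no mixing property, so it is insensitive to possible phase transitions. When there is no gap, we do not identify the constant, and we do not prove the upper bound outside the setting of (ii).

\subsection{Relation to earlier work}

In \cite{G}, existence for $d>2$ and the bound $\E|u_T|^2\lesssim\mu_d(\sqrt T)$ (with a uniform bound for $d>4$) are proved for the scalar model, under \eqref{e.SG} and for $\rho$ large. In \cite{DGsed}, the corresponding upper bounds are proved for Stokes flow in a periodic tank for all $\rho>2$, and are described as expected to be sharp. That work also observes that the linear response to a local change of $\cP$ dominates the nonlinear one. Theorem~\ref{th:sharp}(i) turns this observation into an identity, in which the effective viscosity replaces that of the fluid. Screening by hyperuniformity was proposed by Koch and Shaqfeh \cite{KS} and proved in \cite{DGsed} under a special hyperuniform functional inequality. By Theorem~\ref{th:sharp}(ii), under \eqref{e.SG} alone, a condition on pair correlations is both sufficient and necessary.

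The best existence result we know of is \cite{DGbat}, which assumes $d>2$, $\rho>2$ and pair correlations of order $|x|^{-2-\beta}$ with $\beta>0$. Theorem~\ref{th:exist}(i) is a short extension of the projection argument of \cite{DGsed,DGbat}. For the linear electric field of a planar point process, the analogous criterion is in \cite{SWY,HL}.

Theorem~\ref{th:sharp} relies on two results of \cite{DGhom}, recalled in Proposition~\ref{prop:DG}. The other two theorems do not use homogenization theory. We borrow the extension of fluxes from \cite{D}, the grouping of nearby particles into clusters from \cite{GVGL,DGperc}, and the compactness method from \cite{AL}. Bounding a variance from below by a correlation with an explicit statistic is a classical idea, see for instance \cite{WA}.

\medskip

Section~\ref{sec:structure} states the intermediate results. Section~\ref{sec:main} proves the theorems and the two key propositions. Section~\ref{sec:reg} proves a regularity estimate that needs no gap, and Section~\ref{sec:aux} contains the remaining proofs.

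\section{Structure of the proofs}\label{sec:structure}

We first need ways to make a field admissible. Without a gap we work with clusters. Given $0<\delta\le\frac12$, connect $x_i$ and $x_j$ if $|x_i-x_j|<2+2\delta$, and call \emph{clusters} the connected components $K$ of $\cP$. The sets $K^+=\cup_{x_i\in K}B^{1+\delta}(x_i)$ are pairwise disjoint. We choose $x_K\in K$ and set
\[
r_K=\diam K^+,\qquad B_K=B^{r_K}(x_K)\supset K^+,\qquad\omega=\sum_Kr_K^4\one_{B_K}.
\]

\begin{lem}\label{lem:surgery}
\begin{enumerate}[(i)]
\item Let $\rho>2$. There is a linear map $v\mapsto v^\sharp$ with values in admissible fields such that
\begin{equation}\label{e.sharp}
\|\nabla(v-v^\sharp)\|\lesssim\|\Div v\|+\|\one_\cB Dv\|,
\end{equation}
and $\|v-v^\sharp\|\lesssim\|\one_\cB Dv\|$ if $v$ is solenoidal. This holds on $\dot H^1(\R^d)$, $d\ge3$, with the norm $\|\cdot\|_{L^2}$, and on stationary $H^1$ fields with the norm $\|\cdot\|_2$.
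\item Let $K$ be a bounded cluster (with $r_K\le L/4$ on the torus). For every solenoidal $v\in H^1(B_K)$ there is a solenoidal field $S_Kv\in H^1_0(K^+)$ with zero integral such that
\[
v-S_Kv=\fint_{B_K}v\ \text{ on the particles of $K$},\qquad\|\nabla S_Kv\|_{L^2}\lesssim_\delta r_K^2\|\nabla v\|_{L^2(B_K)}.
\]
\end{enumerate}
\end{lem}

From now on $d\ge3$, except in the proof of Theorem~\ref{th:exist}. Depending on the geometry, let $\cH$ be the space of solenoidal fields in $\dot H^1(\R^d)$, in $H^1_0(Q_L)$, or in $H^1_{\rm per}(Q_L)$ with zero mean. Its norm is $\|Dv\|_{L^2}=\|\nabla v\|_{L^2}$. Let $\cH_\cP$ be the closed subspace of admissible fields, and define $Gg\in\cH_\cP$ by
\[
\int DGg:Dv=\int g\cdot v\qquad\text{for all }v\in\cH_\cP.
\]
Then $G=\Pi G^0$, where $G^0$ is the operator without particles and $\Pi$ is the orthogonal projection onto $\cH_\cP$. Primes refer to a second configuration $\cP'$. For a ball $U$, we define the seminorm
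\[
n_U(g)=\|\nabla Gg\|_{L^2(U)}+\sup\Big\{\int g\cdot\varphi\ :\ \varphi\in\cH\text{ supported in }U,\ \|\nabla\varphi\|_{L^2}\le1\Big\}.
\]
The supremum is bounded both by $C\diam(U)\|g\|_{L^2(U)}$ and by $C\|\nabla G^0g\|_{L^2(U)}$. By Sobolev's inequality, $n_U(g)\lesssim\|g\|_{L^{2d/(d+2)}}$. The next lemma controls the effect of a local change of the particles.

\begin{lem}\label{lem:diff}
Let $\Lambda\ge1$. Assume that for each $v\in\cH_\cP$ there is $\varphi\in\cH$ supported in $U$ with $v-\varphi\in\cH_{\cP'}$ and $\|\nabla\varphi\|_{L^2}\le\Lambda\|\nabla v\|_{L^2(U)}$, and that the same holds with $\cP$ and $\cP'$ exchanged. Then
\[
\Big|\int g\cdot(G'-G)h\Big|\lesssim\Lambda^2\,n_U(g)\,n_U(h).
\]
The assumption holds in the following two cases:
\begin{enumerate}[(a)]
\item $\cP,\cP'\in\cS_\rho$ with $\rho>2$ agree outside $B^\ell(y)\subset\R^d$, with $U=B^{\ell+2}(y)$ and $\Lambda\lesssim1$;
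\item $\cP'=\cP\setminus\{x_i\}$, where $x_i$ belongs to a cluster $K$ as in Lemma~\ref{lem:surgery}(ii) and $B_K$ does not meet the walls, with $U=B_K$ and $\Lambda\lesssim r_K^2$.
\end{enumerate}
\end{lem}

The next five statements are made under the assumptions of Theorem~\ref{th:sharp}. The first one is quoted from the literature. It is written in \cite{DGhom} for Stokes flow, and the scalar model is among the variants covered there (see \cite[Section~1]{DGhom}).

\begin{prop}[{\cite[Theorems~2 and~5]{DGhom}}]\label{prop:DG}
The correctors $\phi_A$ can be chosen stationary and centered, with $\|\phi_A\|_2\lesssim|A|$. Moreover, if $F$ is a random field and $v\in\cH_\cP$ satisfies $\int Dv:D\varphi=\int F:D\varphi$ for all $\varphi\in\cH_\cP$, then $\|[\nabla v]\|_{2,q}\lesssim_q\|[F]\|_{2,q+1}$ for all $2\le q<\infty$.
\end{prop}

\begin{lem}\label{lem:lin}
For deterministic $\varphi\in L^2(\R^d)$ we have $\|\int\varphi\cdot f\|_4\lesssim\|\varphi\|_{L^2}$. In particular, $\nu_f$ has a bounded density.
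\end{lem}

\begin{lem}\label{lem:flux}
There are stationary square-integrable fields $J$ and $J_A$ such that $-\nabla\cdot J=f$, $\nabla\cdot J_A=0$, and, almost everywhere for every admissible $v$,
\[
J:\nabla v=Du:Dv,\qquad J_A:\nabla v=(A+D\phi_A):Dv.
\]
Moreover $\E[J_A]:\nabla\varphi=\bar aA:D\varphi$ for every solenoidal $\varphi$.
\end{lem}

These tools give a homogenization estimate with the optimal scaling for a deterministic force.

\begin{prop}\label{prop:hom}
For deterministic $h\in\Hm(\R^d)$ we have $\E\|Gh-\bar Gh\|_{L^2}^2\lesssim\|h\|_\Hm^2$.
\end{prop}

The force $f$ is random and depends on the particles. However, Proposition~\ref{prop:hom} controls the linear part of the response of $u-\uh$ to a local change of $\cP$, and Lemma~\ref{lem:diff} controls the rest. This leads to the key estimate for Theorem~\ref{th:sharp}. Let $\mathcal T$ be the set of deterministic fields $g$ with $\hat g\in C^\infty_c(\R^d\setminus\{0\})$.

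\begin{prop}\label{prop:key}
For $g\in\mathcal T$ we have $\|\int g\cdot(u-\uh)\|_2\lesssim\|g\|_\Hm$.
\end{prop}

For Theorem~\ref{th:gibbs} we use standard properties of hard spheres. Identity \eqref{e.GNZ} is the Georgii--Nguyen--Zessin formula \cite{NZ}. For \eqref{e.gap}, see \cite{Wu,BCDP}.

\begin{lem}\label{lem:gibbs}
Let $\cP$ be as in Theorem~\ref{th:gibbs}, and let $\delta\le\frac12$ be maximal with $z|B^{2+2\delta}\setminus B^2|\le\frac12$.
\begin{enumerate}[(i)]
\item For bounded $F$, with $x$ ranging over the domain of the centers,
\begin{equation}\label{e.GNZ}
\E\sum_iF(x_i,\cP\setminus\{x_i\})=z\int\E\big[F(x,\cP)\one_{\dist(x,\cP)\ge2}\big]dx.
\end{equation}
\item Given $\cP$ outside a set $U$, the probability that $\cP\cap U=\emptyset$ is at least $e^{-z|U|}$. For $x\in Q_L$ and $r\lesssim L$, we have $\mathbb P[\cP\cap B^r(x)=\emptyset]\lesssim e^{-r/C}$. Also $\E\,\#\cP\simeq L^d$.
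\item The expected number of points of $\cP\cap U$ whose cluster has $r_K\ge t$ is at most $C|U|e^{-t/C}$. In particular $\E\,\omega\lesssim1$.
\item If $z|B^2|\le\frac12$, then for all bounded $Y$,
\begin{equation}\label{e.gap}
\Var Y\le2\,\E\sum_i|Y(\cP)-Y(\cP\setminus\{x_i\})|^2.
\end{equation}
\end{enumerate}
\end{lem}

The lower bound needs only energy estimates. The upper bound also needs the following regularity result.

\begin{lem}\label{lem:reg}
Consider the periodic tank with $d=3$. There is $z_0>0$ such that for $z\le z_0$ and $L$ large, the following holds with probability at least $1-L^{-20}$. All clusters satisfy $r_K\lesssim\log^2L$, and
\[
\|\nabla Gg\|_{L^2(B^{L^{1/4}}(x))}\lesssim L^{1/4}\|g\|_{L^2}\qquad\text{for all }x\in Q_L,\ g\in L^2(Q_L).
\]
\end{lem}

\section{Proofs of the main results}\label{sec:main}

\subsection{Theorem~\ref{th:exist}: Existence and uniqueness}

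By the spectral theorem, $W^{1/2}$ is the best constant in the inequality
\begin{equation}\label{e.W}
|\E[f\cdot v]|\le W^{1/2}\|\nabla v\|_2\qquad\text{for all stationary solenoidal }v.
\end{equation}

\step1 Proof of (i).

If $W<\infty$, the Riesz theorem provides $\nabla u$ in the closure of $\nabla\cV$ such that \eqref{e.weak} holds and $\E|\nabla u|^2\le W$. This field $u$ is a solution.

Testing \eqref{e.massive} with constants gives $\E[mu_T]=0$, so that $\E[f\cdot u_T]=\theta(1-\theta)\bar u_T$. For any solution $u$, equations \eqref{e.massive} and \eqref{e.weak} show that $u_T$ is the minimizer in
\begin{equation}\label{e.ET}
\cE_T:=\min_{v\in\cV}\E\big[\tfrac1Tm|v|^2+|\nabla v-\nabla u|^2\big]=\E|\nabla u|^2-\theta(1-\theta)\bar u_T.
\end{equation}
For the solution just constructed, $\cE_T\downarrow0$ because $\nabla u$ lies in the closure of $\nabla\cV$. Together with \eqref{e.coer}, this proves (i).

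To check \eqref{e.pde}, let $\varphi$ be a bounded admissible random element of $H^1_0(B^R)$. The field $v(\cP,x)=\int\varphi(\cP-y,x-y)dy$ belongs to $\cV$, and \eqref{e.weak} becomes $\E\int(Du:D\varphi-f\cdot\varphi)=0$. It remains to take for $\varphi$ the normalized Riesz representative of the residual of \eqref{e.pde} on $B^R$.

\step2 Proof of (ii).

For a field $w$ with centered stationary gradient, consider the unconstrained problem
\begin{equation}\label{e.ET0}
\cE^0_T(w):=\min_{v\text{ stationary}}\E\big[\tfrac1T|v|^2+|\nabla v-\nabla w|^2\big]=\int\frac{d\nu_{\nabla w}(k)}{1+T|k|^2}.
\end{equation}
Let $u$ be any solution. The minimizer $v=-(\frac1T-\triangle)^{-1}\triangle u$ for $\cE_T^0(u)$ is solenoidal, and $\one_\cB Dv=\one_\cB D(v-u)$. Using $v^\sharp$ as a competitor in \eqref{e.ET}, we get
\begin{equation}\label{e.comp}
\cE_T\lesssim\cE^0_T(u).
\end{equation}
The right-hand side tends to $0$. Hence $\nabla u=\lim_T\nabla u_T$, which proves uniqueness.

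Assume now that a solution exists, or that $\bar u_T$ is bounded along a sequence $T\to\infty$. Then $|\E[f\cdot v]|\le C\|\nabla v\|_2$ for all $v\in\cV$. In the second case this follows from \eqref{e.massive} and the identity $\E[\frac1Tm|u_T|^2+|\nabla u_T|^2]=\theta(1-\theta)\bar u_T$. For stationary solenoidal $v$, Lemma~\ref{lem:surgery}(i) then gives
\[
|\E[f\cdot v]|\le C\|\nabla v^\sharp\|_2+\|v-v^\sharp\|_2\lesssim\|\nabla v\|_2.
\]
Since $W^{1/2}$ is the best constant in \eqref{e.W}, we conclude that $W<\infty$.\qed

\subsection{Theorem~\ref{th:sharp}: Sharp Caflisch--Luke asymptotics}\mbox{}

\step1 Proof of (i) and (ii).

Let $\nu$ be the spectral measure of the centered field $\nabla(u-\uh)$. We apply Proposition~\ref{prop:key} to a scalar function $\gamma$ times each basis vector, and add the results:
\[
\int|\hat\gamma(k)|^2|k|^{-2}d\nu(k)\lesssim\int|\hat\gamma(k)|^2|k|^{-2}dk.
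\]
This holds for all real even $\hat\gamma\in C_c^\infty(\R^d\setminus\{0\})$. Since $\nu$ is even and $\nu(\{0\})=0$, it has a bounded density. It is also finite, so $\int|k|^{-2}d\nu<\infty$ for $d\ge3$. Hence $\nabla(u-\uh)$ is the gradient of a stationary square-integrable field, which is (i).

We have $d\nu_{\nabla\uh}=(2\pi)^{-d}|k|^2|M(k)e|^2s(k)dk$. By (i), $u$ therefore has a stationary square-integrable version if and only if \eqref{e.crit} holds. Such a version is a competitor in \eqref{e.ET}, so $\E[m|u_T|^2]\le T\cE_T\le\E|u|^2$, and $u_T$ is bounded by \eqref{e.coer}. Conversely, if $u_T$ is bounded, any weak limit is such a version. Finally, if $\int(1+|x|^2)|c|<\infty$, then $s$ is even and $C^2$, so $s(k)=s(0)+O(|k|^2)$. This gives the last claim in (ii).

\step2 Proof of \eqref{e.asympt}.

Set $X(y)=\uh(x+y)-\uh(y)$ and $\mu=\mu_d(|x|)$. The field $X$ is stationary, and
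\[
\E|X|^2=(2\pi)^{-d}\int2(1-\cos k\cdot x)\,|M(k)e|^2s(k)\,dk.
\]
For $d=3$, we rescale $k$ by $|x|$ and use dominated convergence and the formula $\int_0^\infty2(1-\cos rt)r^{-2}dr=\pi|t|$. For $d=4$, the regions $|k|\le|x|^{-1}$ and $|k|\ge1$ contribute $O(1)$. In between, replacing $s$ by $s(0)$ costs $o(\log|x|)$, and the cosine then contributes $O(1)$. In both cases $\E|X|^2$ equals the right-hand side of \eqref{e.asympt}, which is of order $\mu$.

Next we show that conditioning does not change this asymptotics. In the integral defining $X(0)$, the unit balls around $0$ and $x$ give a bounded contribution. Lemma~\ref{lem:lin} applied to the rest gives $\|X\|_4^2\lesssim\mu$. Set $\zeta(y)=\one_\cB(y)\one_\cB(x+y)$. By \eqref{e.SG}, $\Var\fint_{B^r}\zeta\lesssim r^{-d}$ uniformly in $x$. Since $\|X(y)-X(0)\|_2\lesssim|y|$, stationarity yields for $r\ge1$
\[
\E[\zeta|X|^2]=\E\fint_{B^r}\zeta|X|^2=\E[\zeta]\,\E|X|^2+O\big(r^{-d/2}\mu+r\mu^{1/2}\big).
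\]
We take $r=\mu^{1/4}$ and note that $\E\zeta=\theta^2+c(x)\to\theta^2$, because $s\in L^1$. By (i), $\|u(x)-u(0)-X(0)\|_2\lesssim1$, and \eqref{e.asympt} follows.

\step3 Proof of \eqref{e.ratesT}.

By \eqref{e.ET0}, $T\cE_T^0(\uh)\simeq\mu_d(\sqrt T)$ and $T\cE^0_T(\psi)\le\E|\psi|^2$. Since $(\cE_T^0)^{1/2}$ is a seminorm, $T\cE^0_T(u)\simeq\mu_d(\sqrt T)$ for $T$ large. Taking $v=u_T$ in \eqref{e.ET0} and using \eqref{e.coer}, we get $\cE_T^0(u)\lesssim\cE_T+\frac1T$. With \eqref{e.comp}, this gives
\[
\theta(1-\theta)(\bar u-\bar u_T)=\cE_T\simeq\tfrac1T\mu_d(\sqrt T).
\]
For $\lambda>1$, the field $u_T$ is a competitor for $\cE_{T/\lambda}$. Hence
\[
\tfrac T\lambda(\cE_{T/\lambda}-\cE_T)\le\E[m|u_T|^2]\le T\cE_T.
\]
For $\lambda$ large but fixed, $\cE_{T/\lambda}\ge2\cE_T$ for all large $T$. We conclude by \eqref{e.coer}.\qed

\subsection{Theorem~\ref{th:gibbs}: Hard spheres at equilibrium}

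Steps 1--4 prove the lower bound and Step 5 proves the upper bounds. Fields are extended to $\R^d$ periodically or by zero. We have $u=Gf$, and we set $\kappa^2=\E\fint_{Q_L}|\nabla u|^2$.

\step1 Energy estimate: $\kappa^2\lesssim1+\sigma_L$.

Since $\E\int_{Q_L}f=0$, testing the equation with $u$ gives
\[
\kappa^2=\E\fint_{Q_L}f\cdot(u-\bar V_L)\lesssim\fint_{Q_L}\E\Big[\int_{B^1(x)}|u-\bar V_L|\Big]dx.
\]
The event $\cP=\emptyset$ has exponentially small probability, while $\fint_{Q_L}|u|+|\bar V_L|\lesssim L^2$ by the deterministic energy estimate. So this event contributes $O(1)$. Otherwise, let $r(x)\lesssim L$ be the least integer $r$ such that $B^r(x)$ contains a particle. Poincar\'e's inequality on that ball gives
\[
\int_{B^1(x)}|u-\bar V_L|\lesssim r(x)\int_{B^{r(x)}(x)}H,\qquad H=|\nabla u|+\sum_i\one_{B_i}|u_i-\bar V_L|.
\]
By Lemma~\ref{lem:gibbs}(ii), $\mathbb P[r(x)=r]\lesssim e^{-r/C}$. The Cauchy--Schwarz inequality now yields
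\[
\kappa^2\lesssim1+\sum_{r\ge1}r^{d+1}e^{-r/C}\Big(\E\fint_{Q_L}H^2\Big)^{\frac12}\lesssim1+\kappa+\sigma_L,
\]
and the claim follows.

\step2 Response to a force on the isolated particles.

Call $x_i$ \emph{isolated} if $\dist(x_i,\cP\setminus\{x_i\})\ge3$, and write $\sum_\iso$ for sums over such points. An isolated point is a cluster by itself. Fix a solenoidal $\varphi_0\in C_c^\infty(B)$ with $\int\varphi_0=0$ and $h_0:=e\cdot\varphi_0\not\equiv0$. For $y\in Q_{L/2}$ and $R\le L/16$ large, set
\[
\varphi=\varphi_0\big(\tfrac{\cdot-y}R\big),\qquad h=e\cdot\varphi,\qquad g=\sum_\iso h(x_i)\,e\one_{B_i},\qquad v=Gg.
\]
We claim that
\begin{equation}\label{e.response}
\E\int|\nabla v|^2\gtrsim R^{d+2}.
\end{equation}
Consider the event that $r_K\le R$ for every cluster such that $B_K$ meets $B^R(y)$. By Lemma~\ref{lem:gibbs}(iii), its probability tends to $1$ as $R\to\infty$, uniformly in $L$ and $y$. On this event set $w=\varphi-\sum_KS_K\varphi$, where the sum runs over those clusters. Otherwise set $w=0$. Then $w\in\cH_\cP$, and
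\[
\E\int|\nabla w|^2\lesssim\int(1+\E\,\omega)|\nabla\varphi|^2\lesssim R^{d-2}.
\]
On the same event, $e\cdot w=h(x_i)+O(R^{-1})$ on each isolated particle. Since $\sum_ih(x_i)^2\lesssim R^d$ always holds, \eqref{e.GNZ} and Lemma~\ref{lem:gibbs}(ii) give
\[
\E\int g\cdot w=|B|\,\E\sum_\iso h(x_i)^2+o(R^d)\ge z|B|e^{-z|B^3|}\int h^2+o(R^d)\gtrsim R^d.
\]
As $\int g\cdot w=\int Dv:Dw$, estimate \eqref{e.response} follows from the Cauchy--Schwarz inequality.

\step3 Fluctuations at scale $R$.

Define
\[
Y_{R,y}=\int g\cdot(u-\bar V_L),\qquad Z_{R,y}=\sum_\iso h(x_i)-z\int h(x)\one_{\dist(x,\cP)\ge3}\,dx.
\]
By \eqref{e.GNZ}, every bounded $F$ satisfies
\begin{equation}\label{e.ibp}
\E[FZ_{R,y}]=\E\sum_\iso h(x_i)\big(F(\cP)-F(\cP\setminus\{x_i\})\big).
\end{equation}
Removing a point changes $Z_{R,y}$ by $O(1)$, so $\E Z_{R,y}^2\lesssim R^d$.

Let $x_i\in B^R(y)$ be isolated, and set $\cP'=\cP\setminus\{x_i\}$ and $f_i=e\one_{B_i}$. Removing $x_i$ does not change which other points are isolated. Thus $f'=f-f_i$ and $g'=g-h(x_i)f_i$. By the symmetry of $G$,
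\[
Y_{R,y}-Y_{R,y}'=\int f_i\cdot v+h(x_i)\int f_i\cdot(u-\bar V_L)-h(x_i)\int f_i\cdot Gf_i-\int g'\cdot(G'-G)f'.
\]
The third term is $O(1)$ by Sobolev's inequality. By Lemma~\ref{lem:diff}(b), the last one is bounded by
\[
C\big(1+\|\nabla v\|_{L^2(B^3(x_i))}\big)\big(1+\|\nabla u\|_{L^2(B^3(x_i))}\big).
\]
We insert this into \eqref{e.ibp}. By the choice of $g$, the first terms add up to an energy:
\[
\sum_\iso h(x_i)\int f_i\cdot v=\int g\cdot v=\int|\nabla v|^2.
\]
The balls $B^3(x_i)$ have bounded overlap, so Young's inequality gives
\[
\E[Y_{R,y}Z_{R,y}]\ge\frac12\E\int|\nabla v|^2-C\,\E\sum_{x_i\in B^R(y)}|u_i-\bar V_L|-C\,\E\int_{B^{2R}(y)}(1+|\nabla u|^2).
\]
On average over $y\in Q_{L/2}$, the last two terms are $O(R^d(1+\sigma_L))$ by Step~1. With \eqref{e.response} and the bound on $Z_{R,y}$, we obtain
\begin{equation}\label{e.scale}
\fint_{Q_{L/2}}\E Y_{R,y}^2\,dy\gtrsim R^{d+4}\qquad\text{whenever }\ C(1+\sigma_L)^{\frac12}\le R\le\tfrac L{16}.
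\end{equation}

\step4 Proof of (i).

Let $X=\one_{Q_L}\sum_\iso\one_{B_i}\,e\cdot(u_i-\bar V_L)$, so that $\E\int X^2\lesssim L^d\sigma_L^2$. We have
\[
Y_{R,y}=\int h_0\big(\tfrac{x-y}R\big)X(x)\,dx+O\Big(R^{-1}\int_{B^{2R}(y)}|X|\Big).
\]
Since $\int h_0=0$, the sum of $|\hat h_0(Rk)|^2$ over dyadic $R$ is bounded uniformly in $k$. Plancherel's identity thus gives
\[
\sum_{R\text{ dyadic}}R^{-2d}\int_{Q_{L/2}}Y_{R,y}^2\,dy\lesssim\int X^2.
\]
If $\sigma_L\ge L$ there is nothing to prove. Otherwise \eqref{e.scale} holds for $C\sqrt L\le R\le L/16$. Summing over the dyadic $R$ in this range, we get $\sigma_L^2\gtrsim\sum_RR^{4-d}\gtrsim\mu_d(L)$.

\step5 Proof of (ii).

By translation invariance, $\E f=0$ and $\E u=0$. Let $\hat f_k$, $k\in\frac{2\pi}L\mathbb Z^3$, be the coefficients of $f$ in the orthonormal Fourier basis. By \eqref{e.gap}, $\E|\hat f_k|^2\lesssim1$. Since $u=\Pi G^0f$,
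\[
\theta\,e\cdot\bar V_L=\kappa^2\le L^{-3}\sum_{k\ne0}|k|^{-2}\E|\hat f_k|^2\lesssim L^{-3}\sum_{0<|k|\le1}|k|^{-2}+1\lesssim1.
\]
Next we apply \eqref{e.gap} to each Fourier coefficient of $u$. With $\cP'=\cP\setminus\{x_i\}$ we have $u-u'=Gf_i-(G'-G)f'$, so that
\begin{equation}\label{e.upper}
\E\int|u|^2\lesssim\E\sum_i\|Gf_i\|_{L^2}^2+\E\sum_i\|(G'-G)f'\|_{L^2}^2.
\end{equation}
The $f_i$ are orthogonal in $L^2$, and $0\le G\le G^0$ as operators on $L^2$. In terms of Hilbert--Schmidt norms, the min-max principle gives
\[
\sum_i\|Gf_i\|_{L^2}^2\lesssim\|G\|_{\rm HS}^2\le\|G^0\|_{\rm HS}^2\lesssim\sum_{k\ne0}|k|^{-4}\lesssim L^4.
\]
The second sum in \eqref{e.upper} is always $O(L^{10})$, so we may restrict to the event of Lemma~\ref{lem:reg}. There $n_{B_K}(g)\lesssim L^{1/4}\|g\|_{L^2}$ for all $g$ and $K$. If $K$ is the cluster of $x_i$, Lemma~\ref{lem:diff}(b) and duality yield
\[
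\|(G'-G)f'\|_{L^2}\lesssim L^{1/4}(\log L)^C\big(1+\|\nabla u\|_{L^2(B_K)}\big).
\]
The balls $B_K$, counted once for each $x_i\in K$, overlap at most $(\log L)^C$ times. So the second term in \eqref{e.upper} is at most $L^{7/2}(\log L)^C(1+\kappa^2)\lesssim L^4$. Hence $\sigma_L^2\lesssim L^{-3}\E\int|u|^2\lesssim L$.\qed

\subsection{Proposition~\ref{prop:hom}: Homogenization for a deterministic force}\mbox{}

\step1 A bilinear estimate.

Set $\cN(h)=[\nabla Gh]+[\nabla G^0h]$. Proposition~\ref{prop:DG} with $F=DG^0h$ gives $\|\cN(h)\|_{2,q}\lesssim\|[\nabla G^0h]\|_{2,q+1}$. If $h$ is deterministic, the right-hand side is at most $\|h\|_\Hm$. Write $n_{y,\ell}=n_{B^{\ell+2}(y)}$, so that $n_{y,\ell}(h)^2\lesssim\int_{B^{\ell+3}(y)}\cN(h)^2$.

For deterministic $g$, set $g_x=g(\cdot-x)$. By stationarity, $\cN(g_x)(y')$ has the law of $\cN(g)(y'-x)$. Hence
\begin{equation}\label{e.n1}
\int\|n_{y,\ell}(g_x)\|_6^2\,dx\lesssim\ell^d\|g\|_\Hm^2.
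\end{equation}
For a possibly random $h$, H\"older's inequality with $\frac16+\frac13=\frac12$ then gives
\begin{equation}\label{e.n2}
\iint\E\big[n_{y,\ell}(g_x)^2\,n_{y,\ell}(h)^2\big]dx\,dy\lesssim\ell^{2d}\|g\|_\Hm^2\|[\nabla G^0h]\|_{2,4}^2.
\end{equation}

\step2 Fluctuations of $v=Gh$.

We normalize $\|h\|_\Hm=1$, so that $\|\nabla v\|_{L^2}\le1$. By \eqref{e.SG}, Lemma~\ref{lem:diff}(a) and \eqref{e.n2},
\[
\int\Var\Big[\int g_x\cdot v\Big]dx\lesssim\|g\|_\Hm^2.
\]
We apply this to $\one_B$ times each basis vector, which belongs to $\Hm$ since $d\ge3$. The field $v$ differs from its moving average on unit balls by $O(\|\nabla v\|_{L^2})$ in $L^2$. Therefore
\begin{equation}\label{e.fluct}
\E\|v-\E v\|_{L^2}^2\lesssim1.
\end{equation}

\step3 Expectation of $v$.

Let $g\in\mathcal T$ with $\|g\|_{L^2}=1$, and set $\varphi=\bar Gg$. Write $D\varphi=c_\alpha A_\alpha$ in a fixed basis $(A_\alpha)$, with summation over $\alpha$, and set $\phi_\alpha=\phi_{A_\alpha}$, $J_\alpha=J_{A_\alpha}$. The $c_\alpha$ are Schwartz functions with $\|\nabla c_\alpha\|_{L^2}\lesssim1$. We compute in two ways the quantity
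\[
I=\E\int c_\alpha J_\alpha:\nabla v=\E\int c_\alpha(A_\alpha+D\phi_\alpha):Dv.
\]
First we split $v=\E v+(v-\E v)$ and integrate by parts in the second term. Lemma~\ref{lem:flux} and \eqref{e.fluct} give
\[
I=\int\bar aD\varphi:D\E v-\E\int(J_\alpha\nabla c_\alpha)\cdot(v-\E v)=\int g\cdot\E v+O(1).
\]
Next, let $w=\varphi+c_\alpha\phi_\alpha$. Both $\Div w$ and $Dw-c_\alpha(A_\alpha+D\phi_\alpha)$ are bounded pointwise by $C|\phi_\alpha||\nabla c_\alpha|$, and $A_\alpha+D\phi_\alpha$ vanishes in $\cB$. By \eqref{e.sharp} and Proposition~\ref{prop:DG}, $\E\|\nabla(w-w^\sharp)\|_{L^2}^2\lesssim1$. Since $\E w=\varphi$, we get
\[
I=\E\int Dw^\sharp:Dv+O(1)=\E\int h\cdot w^\sharp+O(1)=\int h\cdot\varphi+O(1).
\]
As $\int h\cdot\varphi=\int g\cdot\bar Gh$, we have shown $|\int g\cdot(\E v-\bar Gh)|\lesssim1$. Thus $\|\E v-\bar Gh\|_{L^2}\lesssim1$, and we conclude by \eqref{e.fluct}.\qed

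\subsection{Proposition~\ref{prop:key}: Fluctuations of $u-\uh$}

The field $Y(x)=\int g_x\cdot(u-\uh)$ is stationary and centered. Indeed, writing $g=-\nabla\cdot H$ with $H$ Schwartz, we have
\[
Y(x)=\int H_x:\nabla u-\int\bar Gg_x\cdot f.
\]
To compare different configurations, we replace $u$ by a field of finite energy. Fix a nonzero $\chi\in C_c^\infty(B;[0,1])$, and set $\chi_N=\chi(\cdot/N)$ and
\[
f_N=\chi_Nf-\E[J]\nabla\chi_N,\qquad Y_N(x)=\int g_x\cdot(G-\bar G)f_N.
\]
The deterministic term in $f_N$ compensates for the mean stress of the suspension.

\step1 Approximation: $\E\int|Y_N-\chi_NY|^2=o(N^d)$ as $N\to\infty$.

Let $F_N=(J-\E J)\nabla\chi_N$. For $v\in\cH_\cP$, Lemma~\ref{lem:flux} gives
\begin{equation}\label{e.cut}
\int\chi_NDu:Dv=\int\chi_NJ:\nabla v=\int(f_N-F_N)\cdot v.
\end{equation}
In Fourier variables,
\[
\E\|F_N\|_\Hm^2\lesssim N^d\int\Big(\int\frac{|\widehat{\nabla\chi}(k')|^2}{|k'+Nk|^2}dk'\Big)d\nu_{J-\E J}(k)=o(N^d),
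\]
because the inner integral is bounded for $d\ge3$ and tends to $0$ for $k\ne0$.

Given $\varepsilon>0$, choose $w\in\cV$ with $\|\nabla w-\nabla u\|_2\le\varepsilon$. By \eqref{e.sharp}, the field $w_N=(\chi_Nw)^\sharp\in\cH_\cP$ satisfies
\[
\E\|\nabla w_N-\chi_N\nabla u\|_{L^2}^2\lesssim\varepsilon^2N^d+\|w\|_2^2N^{d-2}.
\]
Taking $v=Gf_N-w_N$ in \eqref{e.cut} gives $\|\nabla v\|_{L^2}\lesssim\|\nabla w_N-\chi_N\nabla u\|_{L^2}+\|F_N\|_\Hm$. Since $\varepsilon$ is arbitrary,
\[
\E\|\nabla Gf_N-\chi_N\nabla u\|_{L^2}^2=o(N^d).
\]
Also $\|f_N-\chi_Nf\|_{L^2}^2\lesssim N^{d-2}$. Finally, the commutator of $\chi_N$ with convolution by a Schwartz function, applied to a stationary square-integrable field, is $O(N^{d/2-1})$ in $L^2(\R^d\times\Omega)$. The claim follows from these three facts.

\step2 Variance estimate: $\int\Var Y_N(x)\,dx\lesssim N^d\|g\|_\Hm^2$.

We first check that
\begin{equation}\label{e.fN}
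\|[\nabla G^0f_N]\|_{2,4}^2\lesssim N^d.
\end{equation}
For the deterministic part of $f_N$ this holds by scaling. For $\chi_Nf$, recall that the kernel of $\nabla G^0$ is $O(|x|^{1-d})$. Its restriction to $B$ contributes a bounded field supported in $B^{N+1}$. By Lemma~\ref{lem:lin}, the rest contributes a field $F$ with
\[
\|F(x)\|_4^2\lesssim\int_{|x-y|>1}|x-y|^{2-2d}\chi_N(y)^2dy.
\]
The integral of this bound is $O(N^d)$ since $d\ge3$, and \eqref{e.fN} follows.

Let $\cP'$ agree with $\cP$ outside $B^\ell(y)$. Then
\[
Y_N'(x)-Y_N(x)=\int g_x\cdot(G'-G)f_N'+\int(G-\bar G)g_x\cdot(f_N'-f_N).
\]
The field $f_N'-f_N$ is bounded by $1$ and supported in $B^{\ell+1}(y)\cap B^N$. By Lemma~\ref{lem:diff}(a),
\begin{multline*}
\osc_{B^\ell(y)}Y_N(x)\lesssim n_{y,\ell}(g_x)\,n_{y,\ell}(f_N)\\
+\ell^{\frac d2+1}\one_{|y|\le N+\ell+1}\Big(n_{y,\ell}(g_x)+\|(G-\bar G)g_x\|_{L^2(B^{\ell+1}(y))}\Big).
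\end{multline*}
We take the second moment and integrate over $x$ and $y$. For the first term we use \eqref{e.n2} and \eqref{e.fN}. For the second we use \eqref{e.n1}. For the third we use stationarity and Proposition~\ref{prop:hom}. The result is $O(\ell^CN^d\|g\|_\Hm^2)$, and the claim follows from \eqref{e.SG}.

\step3 Conclusion.

By Steps 1 and 2,
\[
\E[Y^2]\int\chi_N^2\le2\int\Var Y_N+2\,\E\int|Y_N-\chi_NY|^2\lesssim N^d\|g\|_\Hm^2+o(N^d).
\]
We divide by $N^d$ and let $N\to\infty$.\qed

\section{Proof of the regularity result}\label{sec:reg}

\subsection{Lemma~\ref{lem:reg}: Large-scale regularity without a gap}

We take $z$ so small that $\delta=\frac12$. In this proof the constants $C$ are universal, and $L$ is large depending on $z$.

\step1 Geometry of the clusters.

We claim that with probability at least $1-L^{-20}$,
\begin{equation}\label{e.good}
\max_Kr_K\le C\log^2L,\qquad\fint_{B^r(x)}\omega^2\le Cz\quad\text{for all $x$ and }L^{1/4}\le r\le L/4.
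\end{equation}
Partition the torus into equal cubes with side between $3$ and $4$. By Lemma~\ref{lem:gibbs}(ii), the set of cubes that contain a center is stochastically dominated by Bernoulli percolation with parameter $64z$. Let $n_j$ be the size of the percolation cluster of the cube $j$, where cubes that touch are adjacent. Then $r_K\le Cn_j$ if $x_K$ lies in the cube $j$. Counting connected sets gives $\mathbb P[n_j\ge t]\le(Cz)^t$ for integers $t\ge1$. For $z$ small, this implies the first bound in \eqref{e.good}.

Let $t_0=\lceil\log^2L\rceil$. The variables $\min(n_j,t_0)^{14}$ have mean at most $Cz$, are bounded by $t_0^{14}$, and can be split into $O(t_0^3)$ families of independent variables. By Hoeffding's inequality, their average over a ball of radius at least $L^{1/4}$ exceeds the mean by more than $z$ with probability at most $\exp(-z^2L^{3/4}(\log L)^{-C})$. A union bound gives $\sum_{x_K\in B^{2r}(x)}r_K^{14}\le Czr^3$ for all $x$ and $r$ as above. A ball $B_K$ meets at most $Cr_K^3$ balls $B_{K'}$ with $r_{K'}\le r_K$. Hence $\int_{B^r(x)}\omega^2\le C\sum_{x_K\in B^{2r}(x)}r_K^{14}$, which proves \eqref{e.good}.

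From now on we assume \eqref{e.good} and center all balls at a given point. In Steps 2 and 3, $r\le L/4$ and $v\in H^1(B^r)$ is an admissible field such that $\int Dv:D\varphi=0$ for all admissible $\varphi\in H^1_0(B^r)$. We set
\[
\mathsf E(t)=\fint_{B^t}|\nabla v|^2,\qquad\mathsf O(t)=t^{-2}\Big(\fint_{B^t}\Big|v-\fint_{B^t}v\Big|^4\Big)^{\frac12}.
\]

\step2 Caccioppoli inequality: for $L^{1/4}\le t\le r/4$,
\begin{equation}\label{e.cacc}
\mathsf E(t)\le\tfrac12\mathsf E(4t)+C\,\mathsf O(2t).
\end{equation}
We may assume $\int_{B^{2t}}v=0$. Let $\chi$ be a cut-off for $B^t$ in $B^{2t}$ with $|\nabla\chi|\le C/t$. Bogovskii's operator gives $b\in W_0^{1,4}(B^{2t})$ such that $\tilde v=\chi v-b$ is solenoidal and $\|\nabla b\|_{L^4}\le Ct^{-1}\|v\|_{L^4(B^{2t})}$. In the scalar model $b=0$. Set
\[
\varphi=\tilde v-\sum_KS_K\big(\tilde v-\chi(x_K)v\big).
\]
On the particles of $K$, this field equals $\chi(x_K)v$ plus a constant. So $\varphi$ is admissible, and it is supported in $B^{4t}$. On $B_K$ we have
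\[
|\nabla(\tilde v-\chi(x_K)v)|\le Ct^{-1}|v|\one_{B^{2t}}+|\nabla b|+Ct^{-1}r_K|\nabla v|.
\]
Lemma~\ref{lem:surgery}(ii), the Cauchy--Schwarz inequality and \eqref{e.good} then give
\begin{align*}
\int|\nabla\varphi-\chi\nabla v|^2&\le C\int_{B^{2t}}(1+\omega)\big(t^{-2}|v|^2+|\nabla b|^2\big)+\frac{(\log L)^C}{t^2}\int_{B^{4t}}|\nabla v|^2\\
&\le Ct^3\big(\mathsf O(2t)+L^{-1/4}\mathsf E(4t)\big).
\end{align*}
Since $\int Dv:D\varphi=0$, it follows that
\[
\fint_{B^t}|Dv|^2\le C\,\mathsf E(4t)^{\frac12}\big(\mathsf O(2t)+L^{-1/4}\mathsf E(4t)\big)^{\frac12}.
\]
Korn's inequality gives $\mathsf E(t)\le C\fint_{B^t}|Dv|^2+C\mathsf O(2t)$, and \eqref{e.cacc} follows from Young's inequality.

\step3 Comparison with the equation without particles.

Let $\tau=4^{-j_0}$ with $j_0\ge1$ an integer. We claim that for $z$ small depending on $\tau$, and $\tau r\ge L^{1/4}$,
\begin{equation}\label{e.decay}
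\mathsf E(\tau r)\le C\,\mathsf E(r),\qquad\text{with $C$ independent of $\tau$.}
\end{equation}
For solenoidal $\varphi\in C_c^\infty(B^{3r/4})$, we test the equation with $\varphi-\sum_KS_K\varphi$. By \eqref{e.good},
\[
\Big|\fint_{B^r}Dv:D\varphi\Big|\le C\,\mathsf E(r)^{\frac12}\Big(\fint_{B^r}\omega\Big)^{\frac12}\|\nabla\varphi\|_{L^\infty}\le Cz^{\frac14}\,\mathsf E(r)^{\frac12}\|\nabla\varphi\|_{L^\infty}.
\]
Rescale to the unit ball and normalize so that $v$ has zero mean and $\fint_B|\nabla v|^2=1$. The embedding $H^1(B)\subset L^4(B)$ is compact. So for $z$ small, the rescaled field lies within $\tau^2$ in $L^4(B)$ of a field $w$ with $\fint_B|\nabla w|^2\le1$ that solves the homogeneous Stokes (or Laplace) equation in $B^{3/4}$. Interior regularity gives $|\nabla w|\le C$ in $B^{1/2}$. In the original variables, this yields $\mathsf O(t)\le C\mathsf E(r)$ for $\tau r\le t\le r/2$. By \eqref{e.cacc},
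\[
\mathsf E(4^{-j}r)\le\tfrac12\mathsf E(4^{1-j}r)+C\,\mathsf E(r)\qquad\text{for }1\le j\le j_0,
\]
and \eqref{e.decay} follows by iteration.

\step4 Conclusion.

Since $G$ vanishes on constants, we may assume that $g$ has zero mean and $\|g\|_{L^2}=1$. Set $F(r)=\|\nabla Gg\|_{L^2(B^r)}$. Let $v_1\in H^1_0(B^r)$ be the admissible solution with force $g$ in $B^r$, so that $\|\nabla v_1\|_{L^2}\le Cr$. Applying \eqref{e.decay} to $Gg-v_1$ gives
\[
F(\tau r)\le C\tau^{3/2}F(r)+Cr.
\]
We fix $\tau$ such that $C\tau^{1/2}\le\frac12$, which determines $z_0$. Then $F(\tau r)/(\tau r)\le\frac12F(r)/r+C/\tau$. The energy estimate gives $F(L/4)\le CL$. By iteration, $F(r)\lesssim r$ for $L^{1/4}\le r\le L/4$.\qed

\section{Proofs of the other auxiliary results}\label{sec:aux}

\subsection{Lemma~\ref{lem:surgery}: Making a field admissible}

Let $b\in H^1(B)$ be solenoidal. It has a bounded linear extension to a solenoidal field in $H^1_0(B^2)$. In the Stokes model this uses Bogovskii's operator on the annulus. Set $\Psi=\nabla\triangle^{-1}b$ in the scalar model, and $\Psi=\nabla\triangle^{-1}b-(\nabla\triangle^{-1}b)^T$ in the Stokes model. Then
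\begin{equation}\label{e.pot}
\nabla\cdot\Psi=b,\qquad\|\Psi\|_{H^2(B^2)}\lesssim\|b\|_{H^1(B)}.
\end{equation}
For any cut-off $\eta$, the field $\nabla\cdot(\eta\Psi)$ is solenoidal, has zero integral, and equals $b$ on any open set where $\eta=1$.

(i) Let $v$ be solenoidal. On $B_i$, let $b$ be $v$ minus its $L^2(B_i)$-projection onto the kernel of $D$. By Korn's or Poincar\'e's inequality, $\|b\|_{H^1(B_i)}\lesssim\|Dv\|_{L^2(B_i)}$. Let $\eta$ be a cut-off for $B_i$ in $B^{\min(2,\rho/2)}(x_i)$, and set $S_iv=\nabla\cdot(\eta\Psi)$. These fields have disjoint supports, and
\begin{equation}\label{e.Si}
DS_iv=Dv\ \text{ in }B_i,\qquad\|S_iv\|_{H^1}\lesssim\|Dv\|_{L^2(B_i)}.
\end{equation}
For general $v$, let $P$ be the Leray projection, with symbol $P_k$ and $P_0=\mathrm{Id}$. It satisfies $\|\nabla(v-Pv)\|=\|\Div v\|$. Then $v^\sharp=Pv-\sum_iS_iPv$ has the required properties.

(ii) Apply \eqref{e.pot}, rescaled to $B_K$, to $b=v-\fint_{B_K}v$. This gives $\|\Psi\|_{H^2(B_K)}\lesssim r_K^2\|\nabla v\|_{L^2(B_K)}$. Let $\eta$ be the indicator function of $\cup_{x_i\in K}B^{1+\delta/2}(x_i)$, mollified at scale $\delta/4$, and set $S_Kv=\nabla\cdot(\eta\Psi)$.\qed

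\subsection{Lemma~\ref{lem:diff}: Local perturbations}

We write $(\cdot,\cdot)$ and $|\cdot|$ for the scalar product and the norm of $\cH$. Decompose $G^0g=p_1+q_1$ and $G^0h=p_2+q_2$, with $p_1=Gg$, $p_2=Gh$ and $q_j\perp\cH_\cP$. Set $n_1=n_U(g)$ and $n_2=n_U(h)$. By definition of $n_U$,
\begin{equation}\label{e.q}
|(q_j,\varphi)|\lesssim n_j|\varphi|\qquad\text{for all $\varphi\in\cH$ supported in }U.
\end{equation}
By assumption there is $\varphi_j$ supported in $U$ with $p_j-\varphi_j\in\cH_{\cP'}$. Hence $|(1-\Pi')p_j|\le|\varphi_j|\le\Lambda n_j$. Likewise, each $v'\in\cH_{\cP'}$ differs from an element of $\cH_\cP$ by some $\varphi$ supported in $U$ with $|\varphi|\le\Lambda|v'|$. So \eqref{e.q} gives $|\Pi'q_j|\lesssim\Lambda n_j$. Now
\[
\int g\cdot(G'-G)h=(\Pi'q_1,\Pi'q_2)-\big((1-\Pi')p_1,(1-\Pi')p_2\big)+(\Pi'p_1,q_2)+(q_1,\Pi'p_2).
\]
The first two terms are $O(\Lambda^2n_1n_2)$. Since $\Pi'p_1=p_1-\varphi_1+\Pi'\varphi_1$, the third equals $(\varphi_1,\Pi'q_2)-(\varphi_1,q_2)$, which is also $O(\Lambda^2n_1n_2)$. The fourth is symmetric.

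In case (a), take $\varphi=\sum S_iv$, summed over the points of $\cP'\setminus\cP$, and use \eqref{e.Si}. The other direction is the same. In case (b), we have $\cH_\cP\subset\cH_{\cP'}$, and $v'-S_Kv'\in\cH_\cP$ for all $v'\in\cH_{\cP'}$.\qed

\subsection{Lemma~\ref{lem:lin}: Linear statistics}

By density we may assume that $\varphi$ has compact support. Let $\|\varphi\|_{L^2}=1$ and $Y=\int\varphi\cdot f$. The oscillation of $Y$ on $B^\ell(y)$ is at most $a(y)=\int_{B^{\ell+1}(y)}|\varphi|$, and $\sup a^2+\int a^2\lesssim\ell^{2d}$. So \eqref{e.SG} gives $\E Y^2\lesssim1$, which means that $\nu_f$ has a bounded density. The oscillation of $Y^2$ is at most $C(|Y|a+a^2)$. A second use of \eqref{e.SG} gives $\Var Y^2\lesssim1$.\qed

\subsection{Lemma~\ref{lem:flux}: Extended fluxes}

Consider the functional $l(v)=\E[f\cdot v-Du:Dv]$ on all stationary $H^1$ fields. It vanishes on $\cV$. It satisfies $|l(v)|\lesssim\|\nabla v\|_2$, since $\int|k|^{-2}d\nu_f<\infty$. By \eqref{e.sharp},
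\[
|l(v)|=|l(v-v^\sharp)|\lesssim\|\one_\cB Dv\|_2+\|\Div v\|_2.
\]
The Riesz theorem provides stationary square-integrable fields $\Sigma$ and $p$ with $l(v)=\E[\one_\cB\Sigma:Dv+p\Div v]$. Define $J$ by the pointwise identity
\[
J:\nabla v=(Du+\one_\cB\Sigma):Dv+p\Div v.
\]
Then $\E[J:\nabla v]=\E[f\cdot v]$ for all stationary $v$, that is, $-\nabla\cdot J=f$. The same argument applied to $l(v)=-\E[(A+D\phi_A):Dv]$ gives $J_A$.

It suffices to check the last claim for linear $\varphi$. Set $A'=D\varphi$. The field $\varphi+\phi_{A'}$ is admissible and $\E[J_A:\nabla\phi_{A'}]=0$. Hence
\[
\E[J_A]:\nabla\varphi=\E[(A+D\phi_A):(A'+D\phi_{A'})]=\bar aA:A',
\]
as claimed.\qed

\subsection{Lemma~\ref{lem:gibbs}: Properties of hard spheres}

Part (i) is Mecke's formula for the Poisson process, applied to $F$ times the indicator of the hardcore constraint.

(ii) Given the points outside $U$, the partition function in $U$ is at most $e^{z|U|}$, and the empty configuration has weight $1$. This gives the first claim and, with (i), the bound $\E\,\#\cP\gtrsim L^d$. For $r$ large, $B^r(x)\cap Q_{L-2}$ contains $n\gtrsim r$ disjoint balls of radius $3$. If $B^r(x)$ is empty, one can add a point in any subfamily of the $n$ concentric unit balls. So this event has probability at most $(1+z|B|)^{-n}$.

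(iii) If the cluster of $x_i$ has $r_K\ge t$, there is a self-avoiding chain of connected points that starts at $x_i$ and has at least $t/6-1$ steps. By repeated use of \eqref{e.GNZ}, the expected number of chains with $n$ steps that start in $U$ is at most
\[
z|U|\big(z|B^{2+2\delta}\setminus B^2|\big)^n\le z|U|2^{-n}.
\]
This gives the tail bound, and then $\E\,\omega\lesssim\sum_{t\ge1}t^{d+4}e^{-t/C}\lesssim1$.

(iv) Consider the dynamics in which each point dies at rate $1$, and points are proposed with intensity $z$ and accepted if the constraint allows it. By \eqref{e.GNZ} it is reversible, with Dirichlet form $\E\sum_i|Y(\cP)-Y(\cP\setminus\{x_i\})|^2$. Couple two copies through the same proposals and the same deaths of common points. Each point of their symmetric difference disappears at rate $1$ and causes new discrepancies at rate at most $z|B^2|\le\frac12$. So the copies differ at time $t$ with probability at most $CL^de^{-t/2}$. By the spectral theorem, the spectral gap is at least $\frac12$, which is \eqref{e.gap}.\qed

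\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.}, 40:803--847, 1987.

\bibitem{Bat} G.~K.~Batchelor. Sedimentation in a dilute dispersion of spheres. \emph{J. Fluid Mech.}, 52:245--268, 1972.

\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra, and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.}, 232:222--258, 2006.

\bibitem{CL} R.~E.~Caflisch and J.~H.~C.~Luke. Variance in the sedimentation speed of a suspension. \emph{Phys. Fluids}, 28:759--760, 1985.

\bibitem{D} M.~Duerinckx. Effective viscosity of random suspensions without uniform separation. arXiv:2008.13188.

\bibitem{DGfun} M.~Duerinckx and A.~Gloria. Multiscale functional inequalities in probability: Constructive approach. \emph{Ann. H. Lebesgue}, 3, 2020.

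\bibitem{DGhom} M.~Duerinckx and A.~Gloria. Quantitative homogenization theory for random suspensions in steady Stokes flow. \emph{J. \'Ec. polytech. Math.}, 9, 2022. Numbering as in arXiv:2103.06414.

\bibitem{DGsed} M.~Duerinckx and A.~Gloria. Sedimentation of random suspensions and the effect of hyperuniformity. \emph{Ann. PDE}, 8, 2022. arXiv:2004.03240.

\bibitem{DGperc} M.~Duerinckx and A.~Gloria. Continuum percolation in stochastic homogenization and the effective viscosity problem. \emph{Arch. Ration. Mech. Anal.}, 247, 2023.

\bibitem{DGbat} M.~Duerinckx and A.~Gloria. Batchelor's formula and infrared renormalization for sedimentation. arXiv:2607.09995, 2026.

\bibitem{GVGL} D.~G\'erard-Varet and A.~Girodroux-Lavigne. Homogenization of stiff inclusions through network approximation. arXiv:2106.06299.

\bibitem{G} A.~Gloria. A scalar version of the Caflisch-Luke paradox. \emph{Comm. Pure Appl. Math.}, 74, 2021. arXiv:1907.08182.

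\bibitem{HL} M.~Huesmann and T.~Lebl\'e. The link between hyperuniformity, Coulomb energy, and Wasserstein distance to Lebesgue for two-dimensional point processes. arXiv:2404.18588.

\bibitem{KS} D.~L.~Koch and E.~S.~G.~Shaqfeh. Screening in sedimenting suspensions. \emph{J. Fluid Mech.}, 224:275--303, 1991.

\bibitem{NZ} X.~X.~Nguyen and H.~Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.}, 88:105--115, 1979.

\bibitem{PY} M.~D.~Penrose and J.~E.~Yukich. Limit theory for random sequential packing and deposition. \emph{Ann. Appl. Probab.}, 12:272--301, 2002.

\bibitem{SPY} T.~Schreiber, M.~D.~Penrose, and J.~E.~Yukich. Gaussian limits for multidimensional random sequential packing at saturation. \emph{Comm. Math. Phys.}, 272:167--183, 2007.

\bibitem{SWY} M.~Sodin, A.~Wennman, and O.~Yakir. The random Weierstrass zeta function I. Existence, uniqueness, fluctuations. arXiv:2210.09882.

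\bibitem{WA} J.~Wehr and M.~Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.}, 60:287--306, 1990.

\bibitem{Wu} L.~Wu. Estimate of spectral gap for continuous gas. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 40:387--409, 2004.

\end{thebibliography}

\end{document}
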